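\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Mass distribution for KP-I]{Long time distribution of mass for large solutions of the KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the KP-I equation on $\R^2$ with arbitrary data in the energy space. We attach to the datum a measure $\nu$ on the closed upper half-plane, and prove that it gives the mass carried, as $t\to\infty$, by every ray in the closed region of lump velocities. No subsequence of times is needed. In particular, the mass tends to zero in all regions of size $o(t)$ if and only if $\nu(\{0\})=0$. This condition holds for all bounded compactly supported data, and on a dense $G_\delta$ subset of the energy space. It cannot be removed: there are arbitrarily small smooth solutions that keep a fixed amount of mass in the box $|x|\le t^{1/2}$, $|y|\le t^{3/4}$.
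\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Setting}
We write the \emph{Kadomtsev-Petviashvili I equation} (KP-I) as
\begin{equation}\label{KP}
q_t+q_{xxx}-6qq_x=3v_y,\qquad v:=\partial_x^{-1}\partial_yq,
\end{equation}
where $q=q(X,t)\in\R$ and $X=(x,y)\in\R^2$. The function $u=-6q(x,\sqrt3y,t)$ then solves $u_t+u_{xxx}+uu_x-\partial_x^{-1}u_{yy}=0$, which is the normalization of \cite{MMPP}. Ionescu, Kenig and Tataru \cite{IKT} proved that \eqref{KP} is globally well-posed in the energy space
\[
E^1=\{q:\ \|q\|+\|q_x\|+\|v\|<\infty\},\qquad \|\cdot\|:=\|\cdot\|_{L^2(\R^2)}.
\]
The mass $M=\int q^2$ and the energy $\int(q_x^2+3v^2+2q^3)$ are conserved.

Little is known about large solutions as $t\to\infty$. Mendez, Mu\~noz, Poblete and Pozo \cite[Theorem 1.1]{MMPP} proved by virial estimates that every solution in $E^1$ satisfies
\begin{equation}\label{old}
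\liminf_{t\to\infty}\int_{\Omega_1(t)}q^2=0,\qquad \Omega_1(t)=\{|x-\ell_1t^{m_1}|\le t^{b_1},\ |y-\ell_2t^{m_2}|\le t^{b_2}\}.
\end{equation}
Here $\frac53b_1<b_2<3b_1$ and $3b_1+b_2<2$, so that $b_1<\frac37$, and $m_1,m_2<1$ are suitably restricted. They also obtained decay in the far regions $|x|\sim t^p\log^{1+\epsilon}t$ and $|y|\sim t^p\log^{1+\epsilon}t$, $p\geq1$. They left open whether the lower limit in \eqref{old} is a limit.

Their theorem covers KP-II as well. For that equation, Chen \cite{Chen} has recently proved scattering for all localized data. For KP-I, the finer descriptions that we know concern small localized data \cite{HN,HIT,DLP} or explicit rational solutions (see \cite{YY}).

\subsection{New results}
The boxes $\Omega_1(t)$ have size $o(t)$, and lumps travel with nonzero velocities. One may therefore expect that
\begin{equation}\label{dream}
\lim_{t\to\infty}\int_{|X|\le R(t)}q^2(X,t)\,dX=0\qquad\text{whenever }R(t)=o(t).
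\end{equation}
No larger scale is possible in general, because small lumps can be arbitrarily slow. We determine exactly which solutions satisfy \eqref{dream}.

Let $\C_+=\{\Im z>0\}$. To a velocity $V=(V_1,V_2)\in\R^2$ we associate the polynomial and the set
\[
s_V(z)=12z^2-2V_2z+V_1,\qquad Z(V)=\{z\in\R:s_V(z)\le0\}\cup\{z\in\C_+:s_V(z)=0\}.
\]
On the \emph{lump region} $\cP=\{12V_1\ge V_2^2\}$, the set $Z(V)$ is a single point $k(V)$. This point is real exactly when $V$ lies on the parabola $\partial\cP$, and $k(0)=0$. Outside $\cP$, $Z(V)$ is the segment between the two real roots of $s_V$. We write $Z(K)=\bigcup_{V\in K}Z(V)$.

For $\Im w$ large, let $r_w\in L^2$ be the solution, given by Picard iteration (Lemma \ref{miura}), of
\[
i\partial_x^{-1}\partial_yr+r_x+2iwr+r^2=q_0 .
\]

\begin{thm}\label{T1}
Let $q_0\in E^1$, and let $q$ be the solution of \eqref{KP} with datum $q_0$. There is a unique finite positive measure $\nu$ on $\overline{\C_+}$ such that, for $\Im w$ large,
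\begin{equation}\label{nu}
\cR(w):=-4\int_{\R^2}r_w^2\,dX=\int\frac{d\nu(k)}{(w-k)(w-\bar k)},
\end{equation}
and whose restriction to each set $\{\Im k>\delta\}$, $\delta>0$, has finite support. Its total mass is $M$, and the following hold.
\begin{enumerate}
\item[(i)] For every compact set $K\subset\R^2$,
\[
\limsup_{t\to\infty}\int_{tK}q^2(X,t)\,dX\le\nu(Z(K)).
\]
\item[(ii)] For every $V\in\cP$ and every $\epsilon>0$,
\[
\liminf_{t\to\infty}\int_{|X-tV|<\epsilon t}q^2(X,t)\,dX\ge\nu(\{k(V)\}).
\]
\item[(iii)] For every $k\in\C_+$, $\nu(\{k\})$ is an integer multiple of $16\pi\Im k$.
\item[(iv)] If $R(t)/t\to\infty$, then $\int_{|X|\ge R(t)}q^2(X,t)\,dX\to0$.
\end{enumerate}
\end{thm}

By (i) and (ii), the ray $X=tV$, $V\in\cP$, asymptotically carries the mass $\nu(\{k(V)\})$. The case $V=0$ gives the first part of our second result.

\begin{thm}\label{T2}
Let $\mathcal G$ be the set of $q_0\in E^1$ such that $\nu(\{0\})=0$.
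\begin{enumerate}
\item[(i)] If $q_0\in\mathcal G$, then \eqref{dream} holds. If $q_0\notin\mathcal G$, there is $R(t)=o(t)$ for which the limit in \eqref{dream} exists and equals $\nu(\{0\})>0$.
\item[(ii)] $\mathcal G$ is a dense $G_\delta$ subset of $E^1$. It contains every bounded, compactly supported element of $E^1$, of any size.
\end{enumerate}
\end{thm}

For data in $\mathcal G$, the lower limit in \eqref{old} is thus a limit, and $\Omega_1(t)$ may be replaced by any region of size $o(t)$. The last theorem shows that $\mathcal G\ne E^1$, so that \eqref{dream} is false in the energy space.

\begin{thm}\label{T3}
There are smooth data $q_0\in E^1$, of arbitrarily small norm, such that
\[
\liminf_{t\to\infty}\int_{|x|\le t^{1/2},\ |y|\le t^{3/4}}q^2(X,t)\,dX>0.
\]
\end{thm}

\begin{rem}
Theorem \ref{T3} shows that \eqref{old} cannot be extended to all data in centered boxes with $b_1\ge\frac12$ and $b_2\ge\frac34$. For the exceptional data $q_0\notin\mathcal G$, we do not decide whether the lower limit in the smaller boxes $\Omega_1(t)$ is a limit. We do not treat KP-II. Unlike \cite{MMPP}, we use the Lax pair, so our proofs do not apply to perturbations of the equation.
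\end{rem}

\subsection{Lumps and slow solutions}
The lump with parameter $k\in\C_+$ is
\[
-2\partial_x^2\log\big(|x-2ky+12k^2t|^2+(2\Im k)^{-2}\big).
\]
Its velocity is the point $V$ of the interior of $\cP$ with $k(V)=k$, and its mass is $16\pi\Im k$. It is orbitally stable \cite{LW}. Theorem \ref{T1} is therefore a soliton resolution statement at the level of the mass. In the interior of $\cP$, the mass of every solution concentrates on a discrete set of rays, and each ray carries the mass of a whole number of lumps.

The solution in Theorem \ref{T3} is of a different kind. Part of its mass lies on a curved soliton of amplitude $\sim t^{-1/2}$ and length $\sim t^{3/4}$. Its construction was suggested by the rogue waves of infinite order of the focusing Schr\"odinger equation \cite{BLM,BM}, which also come from an essential singularity in the spectral variable. Curved asymptotic solitons of KP were studied in \cite{AKK}.

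\subsection{Idea of proofs}
The function $r_w$ is a complex Miura transform of $q$, and $r_w^2$ is a conserved density for each $w$. The Miura transform was used to prove decay for KP-II by Kenig and Martel \cite{KM}. Local conservation laws with a spectral parameter are central in the work of Killip and Vi\c san on KdV \cite{KV}.

We rescale $X$ and $t$ by the same large factor. In the limit, all these conservation laws are expressed through one positive measure $\mu$ in the variables $(X,t,V)$:
\[
\partial_t\int\frac{d\mu}{s_V(w)}+\operatorname{div}_X\int\frac{V\,d\mu}{s_V(w)}=0 .
\]
Where the mass does not concentrate, $\mu$ is a microlocal defect measure in the sense of G\'erard and Tartar \cite{Ger,Tar}. Where it concentrates, we use a simple instance of the blow-up argument for divergence-free measures, as in \cite{DR}. On linear waves, the weights $1/s_V(w)$ are invariants of the type found by Zakharov and Schulman \cite{ZS}.

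Analytic continuation in $w$ then separates lumps from radiation. The radiation satisfies one monotonicity formula, in the spirit of Martel and Merle \cite{MM}, for each tangent line to $\partial\cP$. These formulas hold only in the rescaled limit, which is enough.

\subsection*{Organization of this paper}
Section \ref{S2} contains the estimates for the Miura transform. Section \ref{S3} proves the conservation laws and the decay in far regions. Section \ref{S4} constructs $\mu$, and Section \ref{S5} proves Theorem \ref{T1} except for (iii). Section \ref{S6} proves (iii) and Theorem \ref{T2}. Section \ref{S7}, which is independent of Sections \ref{S3}--\ref{S6}, proves Theorem \ref{T3}.

\section{Preliminaries}\label{S2}

\subsection{Well-posedness}
Let $\zeta=(\xi,\eta)$ be the variable dual to $X$. Let $H^{s,0}$ be the space with norm $\|(1+\xi^2)^{s/2}\hat f\|$, and put $\cH=H^{1,0}$. We use the following results of \cite{IKT} and \cite[Theorem 1.1]{GM}. For $s\ge1$, \eqref{KP} is globally well-posed in $E^s=\{q\in H^{s,0}:v\in H^{s-1,0}\}$. Moreover, solutions are unique in $L^\infty(0,T;\cH)$.

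The inequality $\|q\|_{L^3}^3\le C\|q\|^{3/2}\|q_x\|\|v\|^{1/2}$ (see \cite{MST}) shows that the mass and the energy control the $E^1$ norm. Given a solution $q$, we fix $K_0,K_1>0$ such that
\begin{equation}\label{K}
\|q(t)\|\le K_0/2,\qquad\|q_x(t)\|\le K_1/2\qquad\text{for all }t.
\end{equation}
They can be chosen uniformly on bounded subsets of $E^1$.

\subsection{The Miura transform}
Throughout, $w\in\C_+$ and $b=\Im w$. The operator $A=i\partial_y+\partial_x^2+2iw\partial_x$ has symbol $-a(\zeta)$, where $a=\eta+\xi^2+2w\xi$. Note that
\begin{equation}\label{a}
|a|\ge2b|\xi|,\qquad|a|\ge c_w\min(1,|\zeta|).
\end{equation}
Let $T=T_w$ be the multiplier with symbol $-i\xi/a$. Then $\|T\|\le1/(2b)$ on $L^2$, and $Tg$ is the only solution in $L^2$ of $Ar=g_x$.

\begin{lem}\label{bil}
For $g\in\cH$ one has
\begin{align}
\|f\,Tg\|&\le Cb^{-1/2}\|g\|_{\cH}\|f\|_{\cH},\label{b1}\\
\|Tf\,Tg\|&\le C_1b^{-5/4}\|g\|^{1/4}\|g_x\|^{3/4}\|f\|.\label{b2}
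\end{align}
\end{lem}

\begin{proof}
If $P_\sigma(s)=\sigma/(\pi(s^2+\sigma^2))$ is the Poisson kernel, then
\[
|T(\zeta)|^2=\frac{\pi|\xi|}{2b}P_{2b|\xi|}(\eta+\xi^2+2\xi\Re w).
\]
Integrating in $\eta$ gives $\|Tg\|_{L^\infty_yL^2_x}\le Cb^{-1/2}\|g\|_\cH$. Since $\cH\subset L^2_yL^\infty_x$, \eqref{b1} follows.

By Cauchy-Schwarz, \eqref{b2} follows from the bound
\[
\int|T(\zeta_1)|^2|T(\zeta-\zeta_1)|^2|\xi_1|^{-3/2}d\zeta_1\le Cb^{-5/2}.
\]
Put $\xi_2=\xi-\xi_1$, $d=\xi_1-\xi_2$ and $N=|\xi_1|+|\xi_2|=\max(|\xi|,|d|)$. We integrate in $\eta_1$ using $P_\sigma*P_{\sigma'}=P_{\sigma+\sigma'}$. The integral is then at most
\[
Cb^{-3}\int\frac{|\xi_1|^{-1/2}\,d\xi_1}{1+\big((c+d^2)/(4bN)\big)^2},
\]
where $c\in\R$ does not depend on $\xi_1$. By scaling, it is enough to bound the last integral uniformly when $b=1$.

The region $|\xi_1|\le1$ contributes at most $4$. If $|d|\le|\xi|/2$, then $N=|\xi|\le4|\xi_1|$. The substitution $d=N^{1/2}s$ leads to $\int(1+(c'+s^2)^2)^{-1}ds$, which is bounded uniformly in $c'$. In the remaining region, $N\le2|d|$ and the integrand is at most $C(1+(d+c/d)^2)^{-1}$. This has a uniformly bounded integral: $|d+c/d|\ge|d|$ if $c>0$, and $\partial_d(d+c/d)\ge1$ if $c\le0$.
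\end{proof}

\begin{lem}\label{miura}
Let $\|q\|\le K_0$ and $\|q_x\|\le K_1$, and assume that $\Theta:=C_1b^{-5/4}K_0^{1/4}K_1^{3/4}<\frac1{16}$. Then the iteration $g\mapsto q-(Tg)^2$, started at $0$, converges in $\cH$ to a solution of
\[
g=q-r^2,\qquad r=r_w:=Tg,
\]
with $\|g\|\le2K_0$ and $\|g_x\|\le2K_1$. This solution is holomorphic in $w$ and analytic in $q\in\cH$. Moreover,
\begin{equation}\label{contr}
\|r\,Tf\|\le2\Theta\|f\|\le\tfrac18\|f\|\qquad(f\in L^2).
\end{equation}
\end{lem}

\begin{proof}
Let $N(f)=\max(\|f\|/K_0,\|f_x\|/K_1)$. By \eqref{b2} and the Leibniz rule, $N(Tf\,Tg)\le2\Theta N(f)N(g)$. Hence the map is a contraction of the ball $N\le2$. The iterates are polynomial in $q$ and holomorphic in $w$, and they converge uniformly. Finally, \eqref{contr} follows from \eqref{b2}.
\end{proof}

The condition on $\Theta$ has the form $b>C_*K_0^{1/5}$, with $C_*=C_0K_1^{3/5}$ and $C_0$ an absolute constant. For the constants in \eqref{K} we put $b_0=C_*K_0^{1/5}$. We also set
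\begin{equation}\label{h}
h=-i(q-r_x-r^2-2iwr)\in L^2,\qquad\text{so that }h_x=r_y.
\end{equation}

\subsection{A commutator estimate}
Fix $\lambda_n\to\infty$, and write $\chi_n=\chi(\cdot/\lambda_n)$ for $\chi\in C_c^\infty(\R^2)$. We call a bounded sequence $(f_n)$ in $\cH$ \emph{admissible} if $\|1_{|\zeta|\le L/\lambda_n}\hat f_n\|\to0$ for every $L$. Sequences bounded in $\cH\cap L^1$ are admissible. Admissibility is preserved by bounded Fourier multipliers. It is also preserved by multiplication by $\chi_n$, by Minkowski's inequality.

\begin{lem}\label{comm}
Let $p(\zeta)$ be bounded and $C^1$ off the origin, with $|\nabla p|\le C(1+|\zeta|^{-1})$. If $(f_n)$ is admissible, then $[p(D),\chi_n]f_n\to0$ in $\cH$.
\end{lem}

\begin{proof}
By Minkowski's inequality, the norm of the commutator is at most
\[
C\int|\hat\chi(\theta)|(1+|\theta|)\,\big\|\big(p(\cdot+\theta/\lambda_n)-p\big)(1+|\xi|)\hat f_n\big\|\,d\theta .
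\]
Fix $\theta$ and $L\ge2|\theta|$. On $|\zeta|\ge L/\lambda_n$ the difference of the symbols is at most $C|\theta|(L^{-1}+\lambda_n^{-1})$. On the complement, $\hat f_n\to0$ in $L^2$. So the inner norm tends to zero, and we conclude by dominated convergence.
\end{proof}

By \eqref{a}, the lemma applies to $T$ and to its transpose $T^t$, whose symbol is $T(-\zeta)$.

\section{Local conservation laws. Decay in far regions}\label{S3}

\subsection{The conservation laws}
For $b>b_0$, let $r=r_w$ be the Miura transform of $q(t)$, and define
\begin{equation}\label{rho}
\rho=-\tfrac13r^2,\qquad j_2=12w\rho-2iqr+\tfrac{4i}3r^3,\qquad j_1=q^2+2wj_2-12w^2\rho .
\end{equation}
These functions are bounded in $L^1(\R^2)$, uniformly in $t$.

\begin{prop}\label{laws}
In the sense of distributions,
\begin{gather}
\partial_tq^2+\partial_x^3q^2+\operatorname{div}J=0,\qquad J=(3v^2-3q_x^2-4q^3,\,-6qv),\label{masslaw}\\
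\partial_t\rho+\partial_xj_1+\partial_yj_2=\sum_{2\le|\gamma|\le3}\partial_X^\gamma F_\gamma,\label{rholaw}
\end{gather}
where the $F_\gamma$ are fixed linear combinations of $r^2$, $r^3$ and $rh$.
\end{prop}

\begin{proof}
All the densities are continuous maps from $E^1$ to $L^1$. By well-posedness we may therefore assume that $q\in C(\R;E^3)$, so that $q(t)$ is a bounded function. A spatial mollification of $q$ solves \eqref{KP} with a forcing term which tends to zero in $L^2$, boundedly in time. Hence it suffices to take $q\in C^1_tH^\infty$ and $v\in C_tH^\infty$ with
\[
q_t+q_{xxx}-6qq_x-3v_y=e,
\]
and to prove both identities up to errors of size $O(\|e\|)$ in $L^1$.

For \eqref{masslaw}, multiply the equation by $2q$. For \eqref{rholaw}, note that the map $q\mapsto g$ is analytic and commutes with translations. Thus $r,h\in C^1_tH^\infty$. At a fixed time, choose $\psi\neq0$ with $\psi_x=(r+iw)\psi$ and $\psi_y=(h-iw^2)\psi$. The Lax operators
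\[
L=i\partial_y+\partial_x^2-q,\qquad B=-4\partial_x^3+6q\partial_x+3q_x-3iv
\]
satisfy $L\psi=0$ and $[L,B]=-q_{xxx}+6qq_x+3v_y=q_t-e$. Hence $\mathcal B=B\psi/\psi$ solves $A\mathcal B+2r\mathcal B_x=q_t-e$. Using \eqref{h} to eliminate the derivatives of $q$, one finds
\[
\mathcal B_x=-r_{xxx}+3h_y+6Pr_x,\qquad P:=q-r_x=ih+r^2+2iwr .
\]
On the other hand, $Ar_t+2(rr_t)_x=q_{xt}$. So $\mathcal N=r_t-\mathcal B_x$ satisfies $\mathcal N=Tf$, where $f=e-2r\mathcal N=e-2rTf$. By \eqref{contr}, $\|\mathcal N\|\le C\|e\|$.

Multiplying $r_t-\mathcal B_x=\mathcal N$ by $2r$ and using $h_x=r_y$, we get
\[
\partial_tr^2+\partial_x^3r^2+\partial_xI_1+\partial_yI_2=2r\mathcal N,
\]
where
\[
I_1=3h^2-3r_x^2-6ihr^2-3r^4-8iwr^3,\qquad I_2=2ir^3-6rh .
\]
By \eqref{h}, $I_2=-3j_2-3i(r^2)_x$. Expanding $P^2$ gives
\[
I_1-2wI_2+12w^2r^2=-3(P^2+r_x^2)=-3q^2+6Pr_x .
\]
Finally, $Pr_x=\partial_x(irh+\frac13r^3+iwr^2)-\frac i2\partial_yr^2$. Dividing by $-3$ gives \eqref{rholaw}.
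\end{proof}

\subsection{Proof of Theorem \ref{T1} (iv)}
Let $m^n_t=\lambda_n^2q^2(\lambda_nX,\lambda_nt)\,dX$. By \eqref{masslaw}, for every smooth function $\varphi$ which is bounded together with its derivatives,
\begin{equation}\label{equi}
|m^n_t(\varphi)-m^n_s(\varphi)|\le C|t-s|\big(\|\nabla\varphi\|_\infty+\lambda_n^{-2}\|\partial_x^3\varphi\|_\infty\big).
\end{equation}
Taking $s=0$ and a cutoff to the exterior of a disc, we get
\[
\limsup_{n\to\infty}m^n_t(\{|X|\ge L\})\le Ct/L.
\]
The sequence $\lambda_n$ is arbitrary, so this proves (iv). \qed

\medskip
It also follows that, along a subsequence, $m_t^n$ converges narrowly to a measure $m_t$ of mass $M$, locally uniformly in $t\ge0$. The limit satisfies
\begin{equation}\label{lip}
m_0=M\delta_0,\qquad|m_t(\varphi)-m_s(\varphi)|\le C|t-s|\,\|\nabla\varphi\|_\infty .
\end{equation}

\section{The limit at the scale $|X|\sim t$}\label{S4}

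\subsection{Preliminaries}
For $F\in L^\infty_tL^1_X$, let $\av F$ be the vague limit on $\R^2\times(0,\infty)$ of $\lambda_n^2F(\lambda_nX,\lambda_nt)\,dX\,dt$. Thus $m:=\av{q^2}=m_t\,dt$. Fix a countable dense subset $W$ of $\{\Im w>b_0\}$. Only countably many limits are needed, and we pass to subsequences without further mention.

For a test function $\chi(X,t)$ we write $\chi_n=\chi(\cdot/\lambda_n,t)$, and $q,g,r$ are then evaluated at time $\lambda_nt$. Errors written $o(1)$ tend to zero for each $t$ and are bounded, so they may be integrated in $t$.

The sequence $q(\lambda_nt)$ is admissible. Indeed, Duhamel's formula and $|\widehat{q^2}|\le CM$ give
\[
|\hat q(\zeta,\lambda_nt)|\le|\hat q_0(\zeta)|+CM\lambda_nt|\xi|.
\]
Since $r^2$ is bounded in $\cH\cap L^1$, the sequence $g=q-r^2$ is admissible as well.

\begin{prop}\label{kin}
There is a positive measure $\mu=\mu_t(dX,dV)\,dt$ with the following properties.
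\begin{enumerate}
\item[(a)] For almost every $t$, the $X$-marginal of $\mu_t$ is $m_t$, and $\int|V|\,d\mu_t\le C$.
\item[(b)] For almost every $t$, the restriction of $\mu_t$ to $\{V\in\operatorname{int}\cP\}$ is a sum of point masses $\alpha\,\delta_{(X,V)}$, each of which satisfies $\Im k(V)\le C_*\alpha^{1/10}$.
\item[(c)] For $w\in W$, $\varphi\in C_c^\infty(\R^2\times(0,\infty))$ and almost every $t$,
\begin{equation}\label{kinlaw}
\int\frac{(\partial_t+V\cdot\nabla_X)\varphi}{s_V(w)}\,d\mu=0,\qquad\int\frac{12\,d\mu_t}{s_V(w)}=\cR(w).
\end{equation}
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. We consider separately the set
\[
\cA=\{(X,t):t>0,\ m_t(\{X\})>0\}
\]
and its complement. The set $\cA$ is Borel, because $m_t(\{X\})$ is upper semicontinuous in $(X,t)$.

\subsection{Localization}
Let $t_0>0$ and $m_{t_0}(\{X_0\})<\alpha\le K_0^2$. Choose a cutoff $0\le\tilde\chi\le1$, equal to $1$ on a disc $D$ around $X_0$, and an open interval $I\ni t_0$, such that $m_t(\tilde\chi^2)<\alpha$ on $\bar I$. For large $n$ and $t\in I$, the function $\tilde q=\tilde\chi_nq$ satisfies $\|\tilde q\|^2\le\alpha$ and $\|\tilde q_x\|\le K_1$. Lemma \ref{miura} then defines $\tilde g$ and $\tilde r$ for all $b>C_*\alpha^{1/10}$, with $\Theta=Cb^{-5/4}\alpha^{1/8}<\frac1{16}$. The sequences $\tilde q$ and $\tilde g$ are admissible.

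Let $\chi\in C_c^\infty(D\times I)$. By Lemma \ref{comm}, \eqref{b1} and \eqref{contr},
\[
\|\chi_n\tilde r^2\|=\|\tilde r\,T(\chi_n\tilde g)\|+o(1)\le2\Theta\|\chi_n\tilde g\|+o(1).
\]
Since $\chi_n\tilde g=\chi_nq-\chi_n\tilde r^2$, we get $\|\chi_n\tilde g\|\le2\|\chi_nq\|+o(1)$. Therefore
\begin{equation}\label{loc1}
\|\chi_n\tilde r\|\le b^{-1}\|\chi_nq\|+o(1),\qquad\|\chi_n\tilde r^2\|\le4\Theta\|\chi_nq\|+o(1).
\end{equation}
If $b>b_0$, then $\chi_n(g-\tilde g)=-(r+\tilde r)\chi_nT(g-\tilde g)$. The same argument gives $\|\chi_n(g-\tilde g)\|\le\frac14\|\chi_n(g-\tilde g)\|+o(1)$. Hence
\begin{equation}\label{loc2}
\|\chi_n(r^2-\tilde r^2)\|+\|\chi_n(r-\tilde r)\|\to0 .
\end{equation}

Let $w\in W$. By \eqref{loc1} and \eqref{loc2}, on $D\times I$ we have $\av{|r|^2}\le b^{-2}m$ and $\av{|r|^4}\le C\alpha^{1/4}m$. By Cauchy-Schwarz, the measures $\av\rho$, $\av{j_1}$, $\av{j_2}$ have bounded densities with respect to $m$. Near a point outside $\cA$ we may take $\alpha$ arbitrarily small, so $\av{|r|^4}$ vanishes on $\cA^c$. Since $r-Tq=-T(r^2)$, Lemma \ref{comm} gives $\av{|r-Tq|^2}\le C\av{|r|^4}$. Thus
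\begin{equation}\label{quad}
\av{r^2}=\av{(Tq)^2},\qquad\av{qr}=\av{q\,Tq},\qquad\av{r^3}=0\qquad\text{on }\cA^c .
\end{equation}

\subsection{The diffuse part}
Put $\beta=\eta/\xi$. The group velocity of linear waves is $V(\zeta)=(3\beta^2-3\xi^2,-6\beta)$. It takes values in $\mathcal Q=\{V_2^2\ge12V_1\}$, and
\begin{equation}\label{tight}
\int|V(\zeta)||\hat q(\zeta,t)|^2d\zeta\le C .
\end{equation}
If $p\in C_c^\infty(\R^2)$, then $p(V(\zeta))$ is a smooth compactly supported function of $(\xi,\beta)$, so Lemma \ref{comm} applies to it. It follows that
\[
\int\chi_n^2\,q\;p(V(D))q=\int\chi_nq\;p(V(D))(\chi_nq)+o(1),
\]
and the integral on the right is nonnegative when $p\ge0$. So the bilinear form $(\varphi,p)\mapsto\av{q\,p(V(D))q}(\varphi)$ is positive. It is therefore given by a positive measure $\mu^0$, carried by $\{V\in\mathcal Q\}$:
\[
\av{q\,p(V(D))q}(\varphi)=\int\varphi(X,t)\,p(V)\,d\mu^0 .
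\]
By \eqref{tight}, this formula extends to all bounded continuous $p$ on $\mathcal Q$. In particular the $(X,t)$-marginal of $\mu^0$ is $m$. Also by \eqref{tight}, $\int|V|\,d\mu^0_t\le C$.

For $V=V(\zeta)$ we have $s_V(w)=3((\beta+2w)^2-\xi^2)$ and $T(\pm\zeta)=-i/(\beta+2w\pm\xi)$. Hence
\[
T(\zeta)T(-\zeta)=\frac{-3}{s_V(w)},\qquad-i\big(T(\zeta)+T(-\zeta)\big)=\frac{V_2-12w}{s_V(w)} .
\]
Both functions are bounded and continuous on $\mathcal Q$. By Lemma \ref{comm}, $\av{(Tq)^2}=\av{q\,T^tTq}$ and $2\av{q\,Tq}=\av{q\,(T+T^t)q}$. From \eqref{rho} and \eqref{quad} we conclude that
\begin{equation}\label{rep}
\big(\av\rho,\av{j_1},\av{j_2}\big)=\int\frac{(1,V_1,V_2)}{s_V(w)}\,\mu^0(\,\cdot\,,dV)\qquad\text{on }\cA^c .
\end{equation}

\subsection{The concentrated part}
We order the coordinates as $(t,x,y)$. By Proposition \ref{laws}, the vector measures $(m,\av J)$ and $(\av\rho,\av{j_1},\av{j_2})$ are divergence free. Write the second one as $e_w\,m$. Let $V(X,t)$ be the density, with respect to $m$, of the absolutely continuous part of $\av J$. Then $\int|V|\,dm_t\le C$ for almost every $t$.

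By the Besicovitch differentiation theorem, $m$-almost every $P_0=(X_0,t_0)\in\cA$ has the following property. As $\delta\to0$, the total variations on the ball $B_\delta(P_0)$ of
\[
\av J-V(P_0)m\qquad\text{and}\qquad(e_w-e_w(P_0))m,\quad w\in W,
\]
are $o(m(B_\delta(P_0)))$. Fix such a point, and write $V=V(P_0)$.

Consider the measures $E\mapsto\delta^{-1}m(P_0+\delta E)$. They give mass at most $2LM$ to each slab $|t|\le L$. By \eqref{lip} and $m_{t_0}(\{X_0\})>0$, their mass in the unit ball is bounded below. Along a sequence $\delta\to0$ they converge to a measure $\tilde m\ne0$, which has finite mass in each slab. Passing to the limit in the divergence equations, we see that $\tilde m$ is invariant under translations in the directions $(1,V)$, $\Re e_w(P_0)$ and $\Im e_w(P_0)$.

A nonzero measure with finite mass in each slab cannot be invariant in a purely spatial direction. Hence $e_w(P_0)$ is a complex multiple of $(1,V)$. The last identity in \eqref{rho} determines the multiple:
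\begin{equation}\label{rep2}
e_w(P_0)=\frac{(1,V_1,V_2)}{s_V(w)},\qquad w\in W .
\end{equation}

We now bound the roots of $s_V$. Take $\alpha>m_{t_0}(\{X_0\})$ and $\tilde r_w$ as in \eqref{loc1}. Let $\chi^\delta$ be a radially decreasing bump function centered at $P_0$, of radius $\delta$. The functions
\[
w\longmapsto\frac{-1}{3\,m((\chi^\delta)^2)}\iint(\chi^\delta_n)^2\,\tilde r_w^2\,dX\,dt
\]
are holomorphic and locally bounded in $\{\Im w>C_*\alpha^{1/10}\}$. We let $n\to\infty$ and then $\delta\to0$, using Montel's theorem each time. The second use is allowed because, by \eqref{loc1}, the first limits are bounded by $(\Im w)^{-2}$. By \eqref{loc2} and \eqref{rep2}, the final limit equals $1/s_V$ on $W$. So $s_V$ has no root in this half-plane. Letting $\alpha$ decrease, we obtain
\begin{equation}\label{height}
\Im k(V)\le C_*\,m_{t_0}(\{X_0\})^{1/10}\qquad\text{if }V\in\cP.
\end{equation}

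\subsection{End of proof of Proposition \ref{kin}}
Let $\mu$ be equal to $\mu^0$ over $\cA^c$, and to $m\otimes\delta_{V(X,t)}$ over $\cA$. Then (a) holds. Property (b) follows from \eqref{height}, since $\mu^0$ does not charge $\operatorname{int}\cP$. The first identity in \eqref{kinlaw} follows from \eqref{rholaw}, \eqref{rep} and \eqref{rep2}.

For the second one, let $\chi$ be a cutoff equal to $1$ near the origin. Test \eqref{rholaw} against $\chi(X/(L\lambda_n))$ between the times $0$ and $\lambda_nt$. In the limit we get, for almost every $t$,
\[
\Big|\int\chi(X/L)\frac{d\mu_t}{s_V(w)}-\int\rho(X,0)\,dX\Big|\le\frac{Ct}L .
\]
Let $L\to\infty$, and note that $12\int\rho(X,0)\,dX=\cR(w)$. \qed

\section{Proof of Theorem \ref{T1}}\label{S5}

\subsection{The measure $\nu$}
Let $U_V$ be the uniform probability measure on $Z(V)$, which is a Dirac mass when $Z(V)$ is a point. Factoring $s_V$, one checks that for $w\in\C_+\setminus Z(V)$,
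\begin{equation}\label{U}
\frac{12}{s_V(w)}=\int\frac{dU_V(z)}{(w-z)(w-\bar z)}.
\end{equation}
Define $\Sigma_t=\mu_t(dX,dV)\,U_V(dz)$ and $\Sigma=\Sigma_t\,dt$. Let $\nu_t$ be the $z$-marginal of $\Sigma_t$. By Proposition \ref{kin}, for almost every $t$ the measure $\nu_t$ has mass $M$ and satisfies \eqref{nu}. Its restriction to $\C_+$ has the form
\begin{equation}\label{disc}
\sum_j\alpha_j\delta_{k_j},\qquad\Im k_j\le C_*\alpha_j^{1/10}<b_0 .
\end{equation}
In particular, only finitely many $k_j$ lie above any given height.

At most one finite measure with this last property satisfies \eqref{nu}. Indeed, the right side of \eqref{nu} is then meromorphic in $\C_+$, with poles $k_j$ and residues $\alpha_j/(2i\Im k_j)$. After subtracting the corresponding terms, one recovers the restriction to $\R$ by Stieltjes inversion. Thus $\nu:=\nu_t$ depends neither on $t$ nor on the sequence $\lambda_n$. Let $V^j$ be the velocity with $k(V^j)=k_j$.

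\subsection{Separation of the conservation laws}
Fix a real test function $\varphi$. Let $\sigma_\varphi$ be the $z$-marginal of $[(\partial_t+V\cdot\nabla_X)\varphi]\,\Sigma$. This is a finite real measure carried by $\R\cup\{k_j\}$. By \eqref{kinlaw} and \eqref{U},
\[
\int\frac{d\sigma_\varphi(z)}{(w-z)(w-\bar z)}=0,\qquad w\in W .
\]
The uniqueness argument above also applies to real signed measures, so $\sigma_\varphi=0$. In other words,
\begin{equation}\label{sep}
\int\theta(z)\,(\partial_t+V\cdot\nabla_X)\varphi\,d\Sigma=0\qquad\text{for every bounded Borel function }\theta.
\end{equation}

Let $V^0\in\cP$, and take for $\theta$ the indicator function of $\{k(V^0)\}$. The measure $U_V$ charges this point only if $V=V^0$. So the $X$-marginal of $\theta\Sigma_t$ is transported with the constant velocity $V^0$. It has mass $\nu(\{k(V^0)\})$, and it is dominated by $m_t$, which tends to $M\delta_0$ as $t\to0$. Consequently, for almost every $t$,
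\begin{equation}\label{ray}
\text{the $X$-marginal of }1_{\{z=k(V^0)\}}\Sigma_t\quad\text{is}\quad\nu(\{k(V^0)\})\,\delta_{tV^0}.
\end{equation}

\subsection{Monotonicity}
Let $\Sigma'$ be the restriction of $\Sigma$ to $z\in\R$. We approximate by sums of products, and remove the cutoff in $X$ using Proposition \ref{kin} (a). Then \eqref{sep} gives $\int(\partial_t+V\cdot\nabla_X)\Phi\,d\Sigma'=0$ for all smooth $\Phi(X,t,z)$ that are bounded, have bounded gradient, and are compactly supported in $z$ and in $t>0$.

Let $0\le\theta\in C_c^\infty(\R)$. Let $G$ be smooth, bounded and nondecreasing, with $G'$ bounded, $G=0$ on $(-\infty,0]$ and $G>0$ on $(0,\infty)$. We obtain, in the sense of distributions,
\[
\frac d{dt}\int\theta(z)\,G(x-2zy+12z^2t)\,d\Sigma'_t=\int\theta(z)\,G'(x-2zy+12z^2t)\,s_V(z)\,d\Sigma_t'\le0,
\]
because $s_V(z)\le0$ for real $z\in Z(V)$. The integral on the left is nonnegative, and it tends to $0$ as $t\to0$ by \eqref{lip}. It therefore vanishes. Since $x-2zy+12z^2t=t\,s_{X/t}(z)$, this means that $z\in Z(X/t)$ holds $\Sigma'$-almost everywhere. By \eqref{ray} with $V^0=V^j$, the same is true on $\{z=k_j\}$. Hence, for almost every $t$,
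\begin{equation}\label{supp}
z\in Z(X/t)\qquad\Sigma_t\text{-almost everywhere}.
\end{equation}

\subsection{End of proof of (i) and (ii)}
Let $K$ be compact, and let $K_\delta$ be its open $\delta$-neighborhood. By \eqref{supp}, $m_t(tK_\delta)\le\nu(Z(\overline{K_\delta}))$ for almost every $t$. By \eqref{lip} and lower semicontinuity on open sets, this also holds at $t=1$. The compact sets $Z(\overline{K_\delta})$ decrease to $Z(K)$ as $\delta\to0$. Therefore $m_1(K)\le\nu(Z(K))$.

Similarly, \eqref{ray} and upper semicontinuity give $m_1(\{V\})\ge\nu(\{k(V)\})$ for $V\in\cP$.

Every sequence $\lambda_n\to\infty$ has a subsequence along which $m_1^n$ converges narrowly to such a measure $m_1$. This proves (i) and (ii). \qed

\section{Compactly supported data. Proof of Theorem \ref{T2}}\label{S6}

Part (i) of Theorem \ref{T2} follows from Theorem \ref{T1}. Apply (i) there to the discs $K=\{|V|\le\epsilon\}$, for which $Z(K)$ decreases to $\{0\}$ as $\epsilon\to0$. When $\nu(\{0\})>0$, apply also (ii) with $V=0$, and take $R(t)=\epsilon(t)t$ with $\epsilon(t)\to0$ slowly enough.

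\subsection{A determinant}
We use the classical Jost solutions of the Lax operator \cite{FA}.

\begin{prop}\label{det}
Let $q\in E^1$ be bounded and supported in a compact set $K$. There is an entire function $\Delta\not\equiv0$ such that, for $\Im w$ large,
\[
\cR(w)=-8\pi i\,\frac{\Delta'(w)}{\Delta(w)}-4\int q .
\]
\end{prop}

\begin{proof}
Let $b$ be large. Since $g=q-r^2\in L^1\cap\cH$, \eqref{a} shows that $\hat f:=-\hat g/a$ belongs to $L^1\cap L^{3/2}$. Indeed, $|\hat f|\le C|\zeta|^{-1}$ on $|\zeta|\le1$, while $1/a$ is bounded and $1/((1+|\xi|)a)$ is square integrable on $|\zeta|\ge1$. Thus $f\in L^\infty\cap L^3$, $Af=g$ and $\nabla f=(r,h)$.

The function $F=e^f$ solves $AF=qF$. As $F-1\in L^3$ and $a$ vanishes only at the origin, we have $F=1+A^{-1}(qF)$. Moreover,
\[
A(F-1-f)=qF-g\in L^1,\qquad F-1-f\in L^{3/2}.
\]
Testing against $\chi(X/L)$ and letting $L\to\infty$ gives $\int qF=\int g$. Hence
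\begin{equation}\label{RF}
\cR(w)=4\int qF-4\int q .
\end{equation}

Let $e_k=e^{ikx-ik^2y}$. Solving the ordinary differential equation in $y$ for each $\xi$, we find that $e_wA^{-1}e_w^{-1}$ acts on compactly supported functions by convolution with
\[
G_w(X)=\frac{\operatorname{sgn}y}{2\pi i}\int_{\xi y<0}e_{w+\xi}(X)\,d\xi .
\]
This kernel is locally $O(|y|^{-1/2})$. By Cauchy's theorem, $G_w-G_{w_0}=\frac1{2\pi i}\int_{w_0}^we_k\,dk$. Define $\mathcal K_w\varphi=G_w*(q\varphi)$ on $L^2(K)$. Then $\mathcal K_w-\mathcal K_{w_0}$ extends to an entire function of $w$ with values in the trace class, and
\[
\mathcal K_w'\varphi=\frac{e_w}{2\pi i}\int qe_w^{-1}\varphi .
\]

The map $\zeta\mapsto a(\zeta)\in\C$ is a diffeomorphism with Jacobian $2b$. Splitting the frequencies at $|a|=b^{1/2}$, we see that $A^{-1}q$ has norm $O(b^{-1/2})$ on $L^2(K)$. So $1-\mathcal K_w$ is invertible for large $b$, and $(1-\mathcal K_w)^{-1}e_w=e_wF$. Fix one such point $w_0$, and put
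\[
\Delta(w)=\det\big[(1-\mathcal K_{w_0})^{-1}(1-\mathcal K_w)\big].
\]
Then $\Delta'/\Delta=-\operatorname{tr}[(1-\mathcal K_w)^{-1}\mathcal K_w']=\frac i{2\pi}\int qF$. We conclude by \eqref{RF}.
\end{proof}

For such data, each $k_j$ is a zero of $\Delta$, of some order $n_j$. Comparing residues gives $\alpha_j=16\pi n_j\Im k_j$, which is Theorem \ref{T1} (iii). Moreover, the $k_j$ do not accumulate at $0$. By \eqref{nu} and dominated convergence,
\[
\nu(\{0\})=\lim_{b\downarrow0}(ib)^2\cR(ib).
\]
This limit is zero, because $\Delta'/\Delta$ has only simple poles. Hence these data belong to $\mathcal G$.

\subsection{General data}
Let $q_0^n\to q_0$ in $E^1$, with associated measures $\nu^n$, and choose common constants $K_0,K_1$. By Lemma \ref{miura}, the corresponding functions $\cR^n(w)$ converge to $\cR(w)$ for $\Im w>b_0$. By \eqref{disc}, the number of atoms of $\nu^n$ above a given height is bounded independently of $n$. So every vague limit point of $(\nu^n)$ satisfies \eqref{nu} and has finite support above each height. By uniqueness, $\nu^n\to\nu$ vaguely.

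It follows that $q_0\mapsto\nu(\{0\})$ is upper semicontinuous, so $\mathcal G$ is a $G_\delta$ set. It is dense because it contains $\partial_xC_c^\infty(\R^2)$, which is dense in $E^1$. This proves Theorem \ref{T2} (ii).

Finally, take $q_0^n\in\partial_xC_c^\infty(\R^2)$, and let $D$ be a small disc around $k\in\C_+$. The integers $\int_D(16\pi\Im z)^{-1}d\nu^n(z)$ converge to $\nu(\{k\})/(16\pi\Im k)$. This proves Theorem \ref{T1} (iii). \qed

\section{Proof of Theorem \ref{T3}}\label{S7}

\subsection{Preliminaries}
We use the binary Darboux transformation of the zero solution \cite{MS}. Let $\phi$ be a smooth solution of
\[
i\phi_y+\phi_{xx}=0,\qquad\phi_t+4\phi_{xxx}=0,
\]
which decays rapidly, with its derivatives, as $x\to+\infty$. Then \eqref{KP} is satisfied by
\begin{equation}\label{darboux}
q=-2\partial_x^2\log\tau,\qquad v=-2\partial_x\partial_y\log\tau,\qquad\text{where }\tau=1+\int_x^\infty|\phi|^2dx' .
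\end{equation}

\begin{lem}\label{trace}
Suppose that $\phi$ is a Schwartz function of $x$, with unitary Fourier transform $\hat\phi$. Put
\[
n_\pm(z)=\int_{\pm(k-z)>0}|\hat\phi(k)|^2dk,\qquad\Lambda=\log\frac{(1+n_+)(1+n_-)}{1+n_++n_-}.
\]
Then $q(t)\in E^1$ for all $t$, and
\[
\int q^2=4\int\Lambda\,dz,\qquad\int(q_x^2+3v^2+2q^3)=48\int z^2\Lambda\,dz .
\]
\end{lem}

\begin{proof}
Since $\tau_x=-|\phi|^2$ and $i\tau_y=\phi_x\bar\phi-\phi\bar\phi_x$, we have $(i\partial_y+\partial_x^2-q)(\phi/\tau)=0$. It follows that the functions
\[
a_0=1,\qquad a_n=2(-2)^{n-1}\,\frac\phi\tau\,\partial_x^{n-1}\bar\phi\quad(n\ge1)
\]
satisfy $(i\partial_y+\partial_x^2-q)a_n+\partial_xa_{n+1}=0$. Define $f_n$ by the formal series $\sum_{n\ge1}\gamma^nf_n=\log\sum_{n\ge0}\gamma^na_n$, and put $r_n=\partial_xf_n$. Each $f_n$ is Schwartz in $x$, and
\[
r_1=q,\qquad i\partial_yf_n+\partial_xr_n+\sum_{l=1}^{n-1}r_lr_{n-l}+r_{n+1}=0 .
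\]
In particular, $r_2=-q_x-iv$ and $r_3=-\partial_xr_2-q^2-i\partial_yf_2$. We integrate the equations with $n=2$ and $n=4$ in $x$, and integrate by parts using $q_y=v_x$. This gives
\begin{equation}\label{flux}
\int q^2dx=-i\partial_y\int f_2\,dx,\qquad\int(q_x^2+3v^2+2q^3)\,dx=i\partial_y\int(f_4-q^2-2qf_2)\,dx .
\end{equation}

As $|y|\to\infty$, each $\partial_x^l\phi$ is bounded in $L^2_x$ and is $O(|y|^{-1/2})$ in $L^\infty_x$. Hence $q^3\in L^1(\R^2)$, and the $x$-integrals of $q^2$, $qf_2$ and $f_n-a_n$ tend to zero. We use the usual asymptotics for the free Schr\"odinger equation. With $k=x/(2y)$ and $\hat\phi$ taken at $y=0$,
\[
\partial_x^l\phi=(2iy)^{-1/2}e^{ix^2/4y}(ik)^l\hat\phi(k)+o_{L^2_x}(1).
\]
In particular $\tau=1+n_\pm(k)+o(1)$ uniformly in $x$, as $y\to\pm\infty$. Therefore
\[
\Big[\int f_n\,dx\Big]_{y=-\infty}^{y=+\infty}=2^ni^{n-1}\int k^{n-1}\Big(\frac{|\hat\phi|^2}{1+n_+}-\frac{|\hat\phi|^2}{1+n_-}\Big)dk=-2^ni^{n-1}\int k^{n-1}\Lambda'\,dk .
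\]
Integrating \eqref{flux} in $y$ proves the lemma.
\end{proof}

\subsection{The solution}
For $0\le\epsilon\le1$ and $t\ge0$, define
\[
\phi^\epsilon(x,y,t)=\frac1{\sqrt{2\pi}}\int_{\R+i\kappa}\exp\Big(ikx-ik^2y+4ik^3t-k^2+\frac i{k+i\epsilon}\Big)dk .
\]
The integrand has Gaussian decay, and the integral does not depend on $\kappa>0$. All derivatives of $\phi^\epsilon$ are $O(e^{-\kappa x})$, uniformly in $\epsilon$ and locally uniformly in $(y,t)$. Let $q^\epsilon,v^\epsilon$ be given by \eqref{darboux}. They converge to $q^0,v^0$ in $C^\infty_{loc}$ as $\epsilon\to0$.

If $\epsilon>0$, we may take $\kappa=0$. Then $\phi^\epsilon$ is Schwartz in $x$, and
\[
|\hat\phi^\epsilon(k)|^2=\exp\Big(-2k^2+\frac{2\epsilon}{k^2+\epsilon^2}\Big).
\]
Since $0\le\Lambda\le\log(1+\min(n_+,n_-))$, we obtain
\[
\Lambda(z)\le\log2+\frac{2\epsilon}{z^2+\epsilon^2}\quad(|z|\le1),\qquad\Lambda(z)\le e^{1-2z^2}\quad(|z|\ge1).
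\]
By Lemma \ref{trace}, the mass and the energy of $q^\epsilon(t)$ are bounded uniformly in $\epsilon$ and $t$. So is its $E^1$ norm. By Fatou's lemma, $q:=q^0$ is a smooth solution of \eqref{KP} in $L^\infty(0,\infty;E^1)$. By uniqueness in $L^\infty(0,T;\cH)$, it is the solution with datum $q(0)$.

\subsection{The curved soliton}
Let $\phi=\phi^0$, and put
\[
\hbar=t^{-1/4},\qquad x=\hbar^{-2}\mathsf x,\qquad y=\hbar^{-3}\mathsf y,\qquad k=\hbar p .
\]
The exponent in the definition of $\phi$ becomes $\hbar^{-1}\Phi(p)-\hbar^2p^2$, where $\Phi=i(p\mathsf x-p^2\mathsf y+4p^3+1/p)$. On horizontal lines,
\[
\Re\Phi(s+i\kappa)=-\kappa\mathsf x+2s\kappa\mathsf y+4\kappa^3-12\kappa s^2+\frac\kappa{s^2+\kappa^2}.
\]
At $(\mathsf x,\mathsf y)=(4,0)$ and $p_0=i/\sqrt2$, one has $\Phi=\Phi'=0$ and $\Phi''<0$. Moreover, $\Re\Phi(p_0+s)\le-6\sqrt2\,s^2$ for real $s$.

By perturbation, there is $\delta\in(0,1)$ with the following property. For $|\mathsf x-4|\le\delta$ and $|\mathsf y|\le\delta$, the function $\Phi$ has a nondegenerate critical point $p_*(\mathsf x,\mathsf y)$ near $p_0$, with $0.6\le\Im p_*\le0.8$, and
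\[
\Re\Phi(p_*+s)\le S-cs^2\quad(s\in\R),\qquad S(\mathsf x,\mathsf y):=\Re\Phi(p_*).
\]
Note that $\partial_{\mathsf x}S=-\Im p_*$ and $S(4,0)=0$. Laplace's method on the line $p_*+\R$ gives, uniformly in this square,
\[
|\phi|^2=\hbar^3|\Phi''(p_*)|^{-1}e^{2S/\hbar}(1+o(1)).
\]
For $\mathsf x\ge4+\delta$ we use the line through $p_*(4+\delta,\mathsf y)$, and obtain
\[
|\phi|^2\le C\hbar^3\exp\big(\hbar^{-1}[2S(4+\delta,\mathsf y)-(\mathsf x-4-\delta)]\big).
\]
Let $I=\int_x^\infty|\phi|^2dx'$. Integrating the last two estimates in $x$, we find that for $|\mathsf x-4|\le\delta/2$ and $|\mathsf y|\le\delta$,
\[
|\phi|^2=2\hbar\,(\Im p_*)\,I\,(1+o(1)).
\]
Hence, for large $t$,
\begin{equation}\label{II}
\hbar I\le|\phi|^2\le2\hbar I .
\end{equation}

Choose $\delta'\in(0,\delta)$ so that $S(4-\delta/2,\mathsf y)>0>S(4+\delta/2,\mathsf y)$ for $|\mathsf y|\le\delta'$. For such $\mathsf y$, as $\mathsf x$ crosses the interval $|\mathsf x-4|\le\delta/2$, the function $I$ decreases from exponentially large to exponentially small values. Let $x_1<x_2$ be the points where $I=1$ and $I=\frac17$. Since $I_x=-|\phi|^2$, \eqref{II} gives $x_2-x_1\le\hbar^{-1}\log7$.

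Now $q=2\partial_x\big(|\phi|^2/(1+I)\big)$. By \eqref{II}, the quotient $|\phi|^2/(1+I)$ is at least $\hbar/2$ at $x_1$ and at most $\hbar/4$ at $x_2$. Thus $|\int_{x_1}^{x_2}q\,dx|\ge\hbar/2$. By Cauchy-Schwarz,
\[
\int_{x_1}^{x_2}q^2dx\ge\frac{\hbar^3}{4\log7}.
\]
Integrating over $|y|\le\delta'\hbar^{-3}$, we conclude that for all large $t$,
\[
\int_{|x|\le5t^{1/2},\ |y|\le t^{3/4}}q^2\,dX\ge\frac{\delta'}{2\log7}.
\]

Finally, consider the solutions $\lambda^2q(\lambda x,\lambda^2y,\lambda^3t)$. Their data tend to zero in $E^1$ as $\lambda\to0$. They keep a positive amount of mass in the box $|x|\le5\lambda^{1/2}t^{1/2}$, $|y|\le\lambda^{1/4}t^{3/4}$. Any $\lambda\le\frac1{25}$ gives Theorem \ref{T3}. \qed

\end{document}
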